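# The coarse Menger conjecture in minor-closed classes: a complete characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_h$ be the complete binary tree of depth $h$ together with two disjoint paths, each attached to the leaves in their natural order. We prove that a minor-closed class of graphs satisfies the coarse Menger conjecture if and only if it omits some $D_h$. In particular, the conjecture holds for planar graphs and for graphs on any fixed surface. It holds for $K_t$-minor-free graphs exactly when $t\le 7$, and for graphs of tree-width at most $t$ exactly when $t\le 5$. We also prove the conjecture in all graphs for three paths at distance two.

## 1. Introduction

Graphs are finite. A class of graphs has the *coarse Menger property* if for all $k\ge0$ and $c\ge1$ there is $\ell$ such that, for every graph $G$ in the class and all $S,T\subseteq V(G)$, either

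* there are $k+1$ $S$–$T$ paths pairwise at distance at least $c$, or
* there are at most $k$ balls of radius $\ell$ whose union meets every $S$–$T$ path.

In the second case we say that the balls *separate* $S$ from $T$.

### Previous results

Albrechtsen, Huynh, Jacobs, Knappe and Wollan [2], and Georgakopoulos and Papasoglu [6], conjectured that the class of all graphs has this property, and proved the case $k=1$. Nguyen, Scott and Seymour [9] disproved the conjecture for all $k\ge2$ and $c\ge3$.

The best positive result for minor-closed classes is due to Divoux, Nguyen, Scott and Seymour [4]. Let $H_\delta^+$ be the complete binary tree of depth $\delta$ with one path through its leaves in order. They proved the property for $H_\delta^+$-minor-free graphs, with radius $(k\delta)^{4k\delta}c$ for $\delta\ge5$. This covers every class that excludes a near-outerplanar minor, including graphs of bounded path-width and graphs of tree-width at most two.

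For planar graphs and graphs of bounded genus the conjecture has remained open; see [1, 4, 8, 11]. It is known for plane graphs with $S\cup T$ on one face [11]. Albrechtsen [1] proved it for graphs whose cycle space is generated by cycles of bounded length, which includes plane graphs with bounded face size.

A weak version, allowing more than $k$ balls, fails in general [10]. It was proved for surfaces by Blažej, Pilipczuk and Protopapas [3] and for all proper minor-closed classes by Liu [8], in both cases with radius independent of $k$. For $c=2$ the conjecture has remained open for every $k\ge2$ (see [8]); weak versions for bounded degree appear in [5, 7].

### New results

Let $\mathbb T_h$ be the complete binary tree of depth $h$, with leaves $u_1,\dots,u_{2^h}$ from left to right. The graph $D_h$ is obtained by adding two new disjoint paths $a_1\cdots a_{2^h}$ and $b_1\cdots b_{2^h}$ and all edges $u_ia_i$ and $u_ib_i$.

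**Theorem 1.** *Let $h,k,c\ge1$, and let $d$ be the least positive integer with*
$$2^d\ge 32k^5(8d)^{6h+3}.\tag{1}$$
*Let $G$ have no $D_h$ minor, and let $S,T\subseteq V(G)$. Then either there are $k+1$ $S$–$T$ paths pairwise at distance at least $c$, or at most $k$ balls of radius $(10^5d)^kc$ separate $S$ from $T$.*

Here $d=O(h\log(h+1)+\log k)$. Since $H_h^+$ is a minor of $D_h$, Theorem 1 extends the main theorem of [4] and asymptotically improves its radius. The excluded minors are best possible.

**Theorem 2.** *A minor-closed class has the coarse Menger property if and only if it omits $D_h$ for some $h$.*

**Corollary 3.**

1. *For every $t$, the $K_{4,t}$-minor-free graphs have the coarse Menger property. Hence so do planar graphs, and the graphs embeddable in any fixed surface.*
2. *The $K_t$-minor-free graphs have the property if and only if $t\le7$.*
3. *The graphs of tree-width at most $t$ have the property if and only if $t\le5$.*

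The first half of our proof excludes no minor. It settles the first open case of the conjecture with $c=2$.

**Theorem 4.** *For every graph $G$ and all $S,T\subseteq V(G)$, either there are three $S$–$T$ paths pairwise at distance at least two, or at most two balls of radius $140000$ separate $S$ from $T$.*

### Method

We follow the outline of [4]: find $k$ distant paths by induction, find an augmenting sequence of "leaps", and merge leaps that are too close. The argument of [4] uses the excluded minor twice, once to make the paths nearly geodesic and once to control the merging.

We replace the first step by a lemma valid in all graphs (Section 2). This reduces the problem to a structure described by a word (Sections 3 and 4). In the second step we merge only selected leaps. The remaining close pairs end up on the same path, and any deep cascade of merges yields a $D_h$ minor (Sections 5 and 6). Section 7 proves sharpness.

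Distances and diameters are always measured in the whole graph.

## 2. Replacing a path by a chain

An *$a$-chain* is a sequence of connected subgraphs, called *blocks*, such that:

* the first block meets $S$ and the last meets $T$;
* consecutive blocks intersect;
* non-consecutive blocks are at distance at least $a$.

A *window* is the union of at least one and at most 18 consecutive blocks.

**Lemma 5.** *Let $Q$ be an $S$–$T$ path in a graph $G$, let $a\ge1$ be an integer, and let $Y$ be the set of vertices within distance $22a$ of $Q$. There is an $a$-chain contained in $G[Y]$ such that every window either has diameter at most $738a$, or is at distance at least $a$ from some $S$–$T$ path of $G[Y]$.*

**Proof.** Call a subgraph *avoidable* if some $S$–$T$ path of $G[Y]$ is at distance more than $18a$ from it. Let $Q$ run from $q_1\in S$ to $t\in T$.

Given $q_i$, let $\sigma_i$ be the shortest initial subpath of $Q[q_i,t]$ that is not avoidable. If there is none, let $\sigma_i=Q[q_i,t]$. Let $q_{i+1}$ be the last vertex of $Q$ within distance $42a$ of $\sigma_i$, and let $\gamma_i$ be a shortest path from $\sigma_i$ to $q_{i+1}$. If $q_{i+1}=t$, put $f=i$ and stop. The construction has the following properties.

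(a) If $\sigma_i$ has more than one vertex, some $S$–$T$ path of $G[Y]$ is at distance at least $18a$ from it. Indeed, $\sigma_i$ minus its last vertex is avoidable.

(b) If $\sigma_i$ is avoidable, then $i=f$, $t\in\sigma_f$, and $\gamma_f$ is the single vertex $t$.

(c) The paths $\sigma_i$ are pairwise at distance at least $42a$. Each $\gamma_i$ has length at most $42a$. For $i<f$ it has length exactly $42a$ and is a shortest path between $\sigma_i$ and $\sigma_{i+1}$.

(d) If $l\notin\{i,i+1\}$, both ends of $\gamma_i$ are at distance at least $42a$ from $\sigma_l$. Hence $\operatorname{dist}(\gamma_i,\sigma_l)\ge21a$.

Also, each $\gamma_i$ lies within distance $21a$ of $Q$.

*Claim. If $i<j$, $u\in\gamma_i$, $v\in\gamma_j$ and $\operatorname{dist}(u,v)<a$, then $j=i+1$ and both $u$ and $v$ are at distance less than $19a$ from $\sigma_j$.*

Suppose not. Using (d) when $j\ge i+2$, one of $u,v$ is at distance at least $19a$ from $\sigma_{i+1}$. A shortest $u$–$v$ path $M$ therefore has distance more than $18a$ from $\sigma_{i+1}$, and it lies in $G[Y]$.

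Follow $\sigma_1,\gamma_1,\sigma_2,\dots$ to $u$, then $M$, and then $\gamma_j,\sigma_{j+1},\dots$ from $v$ to $t$. By (c) and (d), this walk stays at distance more than $18a$ from $\sigma_{i+1}$, so $\sigma_{i+1}$ is avoidable. By (b), $j=i+1=f$ and $v=t\in\sigma_{i+1}$, a contradiction. This proves the claim.

Cut each $\gamma_i$, starting from $\sigma_i$, into *pieces* of length $a$; the last piece of $\gamma_f$ may be shorter. Consider the sequence
$$\sigma_1,\ \text{the pieces of }\gamma_1,\ \sigma_2,\ \text{the pieces of }\gamma_2,\ \dots.$$
By (c), (d) and the claim, two non-consecutive terms can be at distance less than $a$ only if, for some $i$, they are pieces of $\gamma_{i-1}$ and $\gamma_i$ lying within distance $20a$ of $\sigma_i$.

For each $i$ with $\operatorname{dist}(\gamma_{i-1},\gamma_i)<a$, replace $\sigma_i$ and all these pieces by one new block. It consists of the subpaths of $\gamma_{i-1}$ and $\gamma_i$ within distance $20a$ of $\sigma_i$, together with a path of length less than $a$ joining them.

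The new block has diameter at most $41a$, and by the claim it lies within distance $20a$ of $\sigma_i$. Every remaining original term not consecutive with it is at distance at least $21a$ from $\sigma_i$. Two new blocks are at distance at least $2a$, by (c). So the resulting sequence is an $a$-chain in $G[Y]$.

Suppose a window has among its blocks some $\sigma_i$ with more than one vertex. On each side of $\sigma_i$, the next 17 blocks (as far as they exist) are pieces. So the window lies within distance $17a$ of $\sigma_i$, and (a) gives the required path. Every other window has diameter at most $18\cdot41a=738a$. ∎

## 3. Frames

### The graph of a word

Let $w=w_1\cdots w_n$ be a word over $\{1,\dots,k\}$, possibly empty. Let $\nu_j(t)$ be the number of occurrences of $j$ in $w_1\cdots w_t$.

The graph $H(w)$ has vertices $x_0,\dots,x_n$, called *leaps*, and $k$ further disjoint paths
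$$P_j=p_{j,0}\,p_{j,1}\cdots p_{j,\nu_j(n)},$$
whose vertices are called *posts*. For $1\le i\le n$, put $j=w_i$ and $\nu=\nu_j(i)$. The edge $e_i=p_{j,\nu-1}p_{j,\nu}$ is the *rung* at time $i$. The remaining edges are the two *legs* at each time $i$, which we direct as
$$x_{i-1}\to p_{j,\nu},\qquad p_{j,\nu-1}\to x_i .$$

For $0\le t\le n$ define the *slice*
$$\Sigma_t=\{x_t\}\cup\{p_{j,\nu_j(t)}:1\le j\le k\}.$$
The slice $\Sigma_i$ is obtained from $\Sigma_{i-1}$ by moving two vertices along the legs at time $i$. Hence the legs form $k+1$ disjoint paths from $\Sigma_0$ to $\Sigma_n$, possibly trivial, which we call *strands*. Each strand meets each slice exactly once, and alternates between leaps and posts.

For a strand $L$ and an interval $I=[t,t']$, let $L[I]$ be the subpath of $L$ from $\Sigma_t$ to $\Sigma_{t'}$. The rung $e_i$ joins the successor of $x_{i-1}$ to the predecessor of $x_i$. These lie on different strands $L,L'$, and they lie in $L[t,t']\cup L'[t,t']$ whenever $t<i\le t'$.

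### The frame theorem

Fix $G,S,T$ and an integer $r\ge1$. Form $G^+$ by attaching a new pendant path of length $4r+1$ at each vertex of $S$, and another at each vertex of $T$. Let $S'$ and $T'$ be the respective sets of far ends. Distances between vertices of $G$ are unchanged, and every path from $S\cup S'$ to $T\cup T'$ contains an $S$–$T$ path of $G$.

An *$r$-frame of order $k$* consists of a word $w$ over $\{1,\dots,k\}$ and a connected subgraph $G_\alpha\subseteq G^+$, called a *part*, for each vertex or edge $\alpha$ of $H(w)$, such that:

* **(F1)** $G_e$ meets $G_v$ whenever $v$ is an end of $e$. Moreover, $G_v$ meets $S\cup S'$ for $v\in\Sigma_0$, and meets $T\cup T'$ for $v\in\Sigma_n$.
* **(F2)** The parts $X_i:=G_{x_i}$ are pairwise disjoint.
* **(F3)** $\operatorname{dist}(G_\alpha,G_\beta)\ge r$ for distinct $\alpha,\beta$, unless they are two leaps, or an edge and one of its ends.

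Call the parts other than $X_0,\dots,X_n$ *ordinary*. No edge of $H(w)$ joins two leaps, so (F3) gives:

* **(F4)** Each ordinary part is at distance less than $r$ from at most one $X_i$.

**Theorem 6.** *Let $k\ge1$. Suppose that $G$ has $k$ $S$–$T$ paths pairwise at distance at least $540r$, and that no $k$ balls of radius $10^4r$ separate $S$ from $T$. Then there is an $r$-frame of order $k$.*

**Proof.** Apply Lemma 5 to each path with $a=12r$. This gives $k$ chains, in sets $Y_1,\dots,Y_k$ that are pairwise at distance at least $12r$.

Choose any window in each chain. Then some $S'$–$T'$ path is at distance more than $4r$ from all the chosen windows. Indeed, if one window has the second property in Lemma 5, take the path given there. Otherwise all the windows have diameter at most $8856r$; take a path avoiding $k$ balls of radius $10^4r$, one centred in each window. In either case, extend the path along pendant paths.

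**Step 1: an augmenting sequence.** The *height* of a vertex of $G^+$ is its distance from the union of all blocks. A *stem* is a path of length $4r$ from a vertex of height $4r$, its *top*, to a specified block, its *foot*. Heights decrease by one at each step of a stem.

A *bridge* is a path all of whose vertices have height at least $4r$, such that:

* its first vertex is in $S'$ or is the top of a specified *tail stem*;
* its last vertex is in $T'$ or is the top of a specified *head stem*.

Divide each chain into *groups* of nine consecutive blocks, numbered $0,1,\dots$; the last group may be smaller. Call a sequence of bridges $Z_0,\dots,Z_n$ *admissible* if $Z_0$ starts in $S'$ and the following holds for $1\le i\le n$. The head foot of $Z_{i-1}$ and the tail foot of $Z_i$ lie in the same chain, whose index we call $w_i$, and the group number of the former exceeds that of the latter by at least two.

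We claim that some admissible sequence ends in $T'$. Let $y_j$ be the largest number of a group of chain $j$ containing a head foot of an admissible sequence, or $y_j=0$ if there is none. Choose in chain $j$ the window formed by groups $y_j-1$ and $y_j$ (just group $0$ if $y_j=0$). Call the blocks before these windows *early* and those after them *late*. Early blocks are at distance at least $12r$ from late blocks.

Take an $S'$–$T'$ path $Z$ at distance more than $4r$ from these windows. Let $v$ be its first vertex within distance $4r$ of a late block, or its last vertex if there is none. Let $u$ be its last vertex before $v$ within distance $4r$ of an early block, or its first vertex if there is none.

The vertices strictly between $u$ and $v$ have height more than $4r$, as do the ends of $Z$. If $u$ and $v$ both have height at most $4r$, they are non-adjacent. Hence $Z[u,v]$ is a bridge that starts in $S'$ or has an early tail foot, and that ends in $T'$ or has a late head foot. By the definition of the $y_j$, it is the last term of an admissible sequence, and so it cannot have a late head foot. This proves the claim.

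**Step 2: separating the feet.** Take a shortest admissible sequence ending in $T'$. Each group contains at most one tail foot and at most one head foot, since otherwise we could delete an interval of the sequence.

In each group of nine blocks, the feet and their neighbouring blocks therefore account for at most six of the seven inner blocks. Choose a remaining inner block and call it a *gate*. A *zone* is a maximal run of consecutive non-gate blocks of a chain. Distinct zones are at distance at least $12r$, and so are distinct gates. Each foot is at distance at least $12r$ from each gate.

Let $\alpha_i$ be the zone of the tail foot of $Z_i$, and $\beta_i$ the zone of the head foot of $Z_{i-1}$. A full group lies between these feet, so $\alpha_i<\beta_i$ in the order along chain $w_i$.

Pass to a shortest subsequence, with the same first and last terms, in which $\alpha_i$ and $\beta_i$ still lie on a common chain $w_i$ with $\alpha_i<\beta_i$ for every $i\ge1$. Then
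$$\alpha_i<\beta_i\le\alpha_{i'}<\beta_{i'}\qquad\text{whenever } i<i' \text{ and } w_i=w_{i'},\tag{2}$$
because if $\alpha_{i'}<\beta_i$ we could delete $Z_i,\dots,Z_{i'-1}$. So each zone receives at most two stems. If it receives two, they are the head stem of some $Z_{i-1}$ and the tail stem of some $Z_{i'}$ with $i<i'$.

**Step 3: separating the stems.** From now on the $Z_i$ may be connected subgraphs other than paths. Apply the following operations for as long as possible.

* If two terms intersect, replace them by their union.
* If the two stems at some zone have tops at distance less than $6r$, replace their two terms by the union of those terms and a shortest path between the tops. Call this path a *connector*.

In both cases, discard all terms in between. The new term keeps only the tail stem of the earlier term and the head stem of the later term, where these exist. Each operation deletes an interval of the triples $(w_i,\alpha_i,\beta_i)$, so (2) is preserved.

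At the end the $Z_i$ are disjoint, and the remaining stems satisfy the following.

(i) *Every connector has height more than $r$ throughout, and is at distance at least $r$ from every stem.* Each of its vertices is at distance less than $3r$ from one of its ends, and so within $7r$ of a zone that now receives no stem. Every stem lies within $4r$ of another zone.

(ii) *A vertex of height at least $2r$ on a stem is at distance at least $r$ from every other stem.* Stems at different zones are at distance at least $4r$. For stems at the same zone, a violation would put their tops at distance less than $2r+r+3r=6r$.

**Step 4: the frame.** Let $w=w_1\cdots w_n$. Let $G_{e_i}$ be a gate between $\alpha_i$ and $\beta_i$. By (2), these gates occur in order of time along each chain. They divide the rest of chain $j$ into subchains corresponding to $p_{j,0},p_{j,1},\dots$, and the stems correspond to the legs of $H(w)$. Define the remaining parts as follows.

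* The part of a post is its subchain, together with the portions of height at most $2r$ of the stems with feet in that subchain.
* The part of a leg is the portion of its stem with heights in $[2r,3r]$.
* $X_i$ is $Z_i$ together with the portions of its stems of height at least $3r$.

Property (F1) is clear. Property (F2) follows from (i), (ii) and the disjointness of the $Z_i$, since vertices of $Z_i$ outside connectors have height at least $4r$.

For (F3), the parts of posts and rungs lie within $2r$ of their blocks, so non-incident ones are at distance at least $8r$. For all other pairs covered by (F3), any two vertices either differ in height by at least $r$ or are covered by (i) or (ii). ∎

## 4. Routing through a frame

Fix an $r$-frame of order $k$. A *cluster system* is a family of pairwise disjoint connected subgraphs of $G^+$, called *clusters*, such that each $X_i$ is contained in one of them.

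A cluster system partitions $\{0,\dots,n\}$ into intervals. The first interval starts at $0$. An interval starting at $i$ ends at the largest $i'$ such that $X_{i'}$ is in the same cluster as $X_i$, and the next interval starts at $i'+1$. We call that cluster the *cluster of the interval*. Distinct intervals have distinct clusters.

Form $H'$ from $H(w)$ as follows. For $1\le i\le n$, delete the rung $e_i$ if an interval starts at $i$, and otherwise delete the two legs at time $i$. Then identify the leaps in each interval to a single vertex.

Direct the remaining rungs along the paths $P_j$. In $H'$, the vertices arising from $\Sigma_0$ have in-degree zero and all others have in-degree one. The same holds for $\Sigma_n$ and out-degrees. Times increase along directed paths. So $H'$ is the union of $k+1$ disjoint paths from $\Sigma_0$ to $\Sigma_n$.

**Lemma 7.** *Let $r\ge c$, and suppose a cluster system satisfies the following.*

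1. *Every vertex of a cluster outside $X_0\cup\dots\cup X_n$ is at distance at least $c$ from every ordinary part.*
2. *If the clusters of two intervals are at distance less than $c$, the corresponding vertices lie on the same path of $H'$.*

*Then $G$ has $k+1$ $S$–$T$ paths pairwise at distance at least $c$.*

**Proof.** In each path of $H'$, replace posts and edges by their parts, and intervals by their clusters. By (F1) this gives a connected subgraph meeting $S\cup S'$ and $T\cup T'$.

Suppose $X_i$ lies in the cluster of an interval $I$, and a leg at $x_i$ survives in $H'$. Then $i$ is an end of some interval, which has the same cluster as $I$ and so equals $I$. Thus the leg is on the same path as $I$. Now (F3) and the two hypotheses show that the $k+1$ subgraphs are pairwise at distance at least $c$. ∎

**Proof of Theorem 4.** We use the two-path theorem [2, 6]: for every $c$, either there are two $S$–$T$ paths at distance at least $c$, or one ball of radius $129c$ separates $S$ from $T$.

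Suppose the second outcome of Theorem 4 fails. Since $129\cdot1080<140000$, there are two $S$–$T$ paths at distance at least $1080$. Theorem 6 gives a $2$-frame of order two. Take as clusters the components of the subgraph of $G^+$ induced on $\bigcup_i V(X_i)$. Both hypotheses of Lemma 7 hold vacuously with $c=2$. ∎

## 5. Finding $D_h$

Fix $h,k,d$ satisfying (1), and put $m=(8d)^{2h+1}$. Thus $2^d\ge32k^5m^3$. The next lemma is a two-order version of [4, 3.2].

**Lemma 8.** *Let $R$ be a subdivision of $\mathbb T_d$, and let $U$ be a set of at least $m$ of its leaves, equipped with two linear orders. Then $R$ contains a subdivision of $\mathbb T_{h+1}$ with leaves in $U$ such that, for a suitable choice of left and right children, its left-to-right leaf order agrees with the first order, and agrees with or reverses the second.*

**Proof.** Call two sets *separated* in an order if one entirely precedes the other. We show by induction on $g$ that any $W\subseteq U$ with $|W|\ge(8d)^g$ contains the leaves of a subdivided $\mathbb T_g$ in which, at each branch vertex, the leaf sets of the two sides are separated in both orders. All subtrees inherit their rooting from $R$, and the root counts as a branch vertex.

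The case $g=0$ is trivial. For $g\ge1$, descend from the root of $R$, always into a side containing at least as many members of $W$ as the other. The $d$ discarded sides contain $|W|-1\ge|W|/2$ members in total. So some branch vertex has at least $|W|/(2d)$ members on each side.

Two disjoint sets can be separated in one order while keeping at least half of each. Scan the order until half of one set has been seen, and keep the seen part of that set and the unseen part of the other. Doing this for both orders leaves at least $(8d)^{g-1}$ members on each side, and the induction hypothesis applies to both sides.

Take $g=2h+1$, and choose left and right according to the first order. Colour a branch vertex red if the second order ranks its two sides in the same way, and blue otherwise. By induction from the root, a coloured tree of depth $g_1+g_2-1$ contains a subdivided $\mathbb T_{g_1}$ with red branch vertices or a subdivided $\mathbb T_{g_2}$ with blue branch vertices, with leaves among the original leaves. Take $g_1=g_2=h+1$. ∎

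Write $R^\circ$ for $R$ minus its leaves.

**Lemma 9.** *In a graph with no $D_h$ minor, let $R$ be a subdivision of $\mathbb T_d$, and let $A,B$ be disjoint paths avoiding $R^\circ$. Let $U$ be a set of leaves of $R$. Suppose that $Y_u\ni u$ $(u\in U)$ are pairwise disjoint connected subgraphs avoiding $R^\circ\cup A\cup B$, each with a neighbour in $A$ and a neighbour in $B$. Then $|U|<m$.*

**Proof.** Suppose $|U|\ge m$. Choose a neighbour of each $Y_u$ on each path, and order $U$ along $A$ and along $B$, breaking ties arbitrarily. Choose the tie-breaking once and apply Lemma 8. If the chosen neighbours are distinct on each path, then contracting each $Y_u$ gives a subdivision of $D_{h+1}$, and hence a $D_h$ minor. ∎

The proof requires distinct neighbours, and **we include this in the hypothesis of Lemma 9**: the neighbours on $A$ can be chosen distinct for distinct $u$, and likewise on $B$. We verify this in each application.

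We also use the standard fact that a family of intervals with at most $q$ through any point can be partitioned into $q$ families of pairwise disjoint intervals.

## 6. Proof of Theorem 1

**Proposition 10.** *Suppose that $G$ has no $D_h$ minor, and that there is an $r$-frame of order $k$ with $r=(2d+3)c$. Then $G$ has $k+1$ $S$–$T$ paths pairwise at distance at least $c$.*

Fix such a frame. Write $H=H(w)$ and $\lambda=2(d+1)c$, so that $r=\lambda+c$. As $D_h$ has minimum degree at least two, $G^+$ has no $D_h$ minor.

### Classes and marking

A *chord* is a path of length less than $\lambda$ between two distinct parts $X_i,X_{i'}$, with no internal vertex in $X_0\cup\dots\cup X_n$. By (F4), chords are at distance at least $c$ from ordinary parts.

The chords define a graph on $\{0,\dots,n\}$. We call the vertex sets of its components *classes*. If $\operatorname{dist}(X_i,X_{i'})<\lambda$, then $i$ and $i'$ are in the same class.

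For a class $\Gamma$, put $I(\Gamma)=[\min\Gamma,\max\Gamma]$. Let $U_\Gamma$ be the union of the $X_i$ with $i\in\Gamma$ and all chords between them. Every vertex of $U_\Gamma$ is at distance less than $\lambda/2$ from one of these $X_i$. So the connected graphs $U_\Gamma$ are pairwise disjoint, and
$$\operatorname{dist}(U_\Gamma,X_i)>\lambda/2\qquad\text{for } i\notin\Gamma.\tag{3}$$

Call $\Gamma$ *straight* if its leaps all lie on one strand $L$, and all posts of $L[I(\Gamma)]$ lie on the same $P_j$. In that case write $\sigma(\Gamma)=L[I(\Gamma)]$.

Process the classes in increasing order of their maxima, and *mark* $\Gamma$ if either

* $\Gamma$ is not straight, or
* $\Gamma$ is straight and $\sigma(\Gamma)$ contains a leap of a marked class with smaller maximum.

Singleton classes are never marked.

**Lemma 11.** *There is no subdivision $R$ of $\mathbb T_d$ in $G^+$ such that the leaves of $R$ lie in the graphs $U_\Gamma$ of distinct marked classes, and $R^\circ$ avoids all parts of the frame and every $U_\Gamma$ with $\Gamma$ marked.*

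**Proof.** Suppose $R$ exists. For each edge $e=uv$ of $H$, choose a minimal path in $G_e$ from $G_u$ to $G_v$. Contract each $G_v$ to a vertex and each chosen path to an edge. By (F2) and (F3), we obtain a minor of $G^+$ containing $H$ as a subgraph, and we work in this minor. Here $U_\Gamma$ meets $H$ exactly in the leaps of $\Gamma$, and $R^\circ$ avoids $H$.

Let $\mathcal A$ be the family of the $2^d$ classes containing the leaves of $R$. We shrink $\mathcal A$ in stages.

**Step 1: disjoint intervals.** Discard the classes containing $0$ or $n$. Fix $t$, and suppose $t\in I(\Gamma)$. Then the predecessor of $x_{\min\Gamma}$ is some $p_{j,\nu}$ with $\nu<\nu_j(t)$, and the successor of $x_{\max\Gamma}$ is some $p_{j',\nu'}$ with $\nu'>\nu_{j'}(t)$.

For each pair $(j,j')$, apply Lemma 9 to the graphs $U_\Gamma$ and the two disjoint paths
$$\{p_{j,\nu}:\nu<\nu_j(t)\},\qquad \{p_{j',\nu'}:\nu'>\nu_{j'}(t)\}.$$
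The neighbours are distinct, because distinct leaps have distinct predecessors and distinct successors. So fewer than $k^2m$ of the intervals contain $t$. Losing a factor of at most $k^2m$, we may assume that the intervals $I(\Gamma)$, $\Gamma\in\mathcal A$, are disjoint.

For $\Gamma\in\mathcal A$, let $N_\Gamma$ be a minimal path in $U_\Gamma$ from its leaf of $R$ to a leap, its *landing leap*. Losing a factor $k+1\le 2k$, assume that all landing leaps lie on one strand $L$. Put $\Lambda_\Gamma=L[I(\Gamma)]$.

Keep every other class, in the order of the intervals. The paths $\Lambda_\Gamma$ are now disjoint, since a discarded landing leap lies strictly between any two of them. We have
$$|\mathcal A|\ge\frac{2^d-2}{4k^3m}\ge7k^2m^2 .$$

**Step 2: a special chord.** Call a rung $e_i$ *local* to $\Gamma$ if $\min\Gamma<i\le\max\Gamma$ and it has an end on $L$. That end lies in $\Lambda_\Gamma$. Since $|\Gamma|\ge2$, there is a local rung: if $x_i$ is the landing leap, then $e_i$ or $e_{i+1}$ is local.

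Suppose all rungs local to $\Gamma$ lead from $L$ to the same strand $L'$, which we then call the *partner* of $\Gamma$. In this case all posts of $\Lambda_\Gamma$ lie on one $P_j$. Otherwise some internal leap $x_i$ of $\Lambda_\Gamma$ has $w_i\ne w_{i+1}$. The local rungs $e_i$ and $e_{i+1}$ then lead to two distinct vertices of $\Sigma_i$, and hence to different strands.

For each $\Gamma$ with a partner, we choose a chord $E_\Gamma$ from a leap $x_y\in\Lambda_\Gamma$ to a leap $x_z$.

*Case (a): some leap of $\Gamma$ is not on $L$.* Choose a chord of $U_\Gamma$ with $x_y\in L$ and $x_z\notin L$.

*Case (b): all leaps of $\Gamma$ are on $L$.* Among the marked classes whose leaps all lie in $\Lambda_\Gamma$, let $\Gamma^0$ have the smallest maximum. Such classes exist, as $\Gamma$ is one. The class $\Gamma^0$ is straight and marked. So $\sigma(\Gamma^0)$ contains a leap of a marked class $\Gamma'$ with $\max\Gamma'<\max\Gamma^0$.

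By the choice of $\Gamma^0$, not all leaps of $\Gamma'$ lie in $\sigma(\Gamma^0)$. Choose a chord $E_\Gamma$ of $U_{\Gamma'}$ with $x_y\in\sigma(\Gamma^0)$ and $x_z\notin\sigma(\Gamma^0)$. Since $y\notin\Gamma^0$, there is also a chord $E'_\Gamma$ of $U_{\Gamma^0}$ between leaps $x_\alpha,x_\beta$ with $\alpha<y<\beta$. These two chords are disjoint. If $x_z\in L$, then $z<\min\Gamma^0$, and so
$$z<\alpha<y<\beta.\tag{4}$$

In both cases $z\le\max\Gamma$, and $z<y$ implies $y>\min\Gamma$. Moreover:

(∗) Each chord chosen for $\Gamma$ belongs to a marked class whose maximum lies in $I(\Gamma)$.

Put $Y_\Gamma=N_\Gamma\cup\Lambda_\Gamma\cup(E_\Gamma-x_z)$ if $\Gamma$ has a partner, and $Y_\Gamma=N_\Gamma\cup\Lambda_\Gamma$ otherwise. Each $Y_\Gamma$ is connected, avoids $R^\circ$, and meets $H$ only in $\Lambda_\Gamma$. By (∗) and Step 1, these graphs are pairwise disjoint, and the leaps $x_z$ are distinct for distinct $\Gamma$.

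Rungs local to distinct classes of $\mathcal A$ have no common end outside $L$. Indeed, suppose a post $p$ is an end of rungs $e_i,e_{i'}$ with $i<i'$ whose other ends are both on $L$. Then $i,i'$ are consecutive occurrences of a letter, and $L$ contains $x_i$ and $x_{i'-1}$. This can occur for different classes, so we make one further selection to exclude it.

For each $\Gamma$, designate one local rung if it has a partner, and otherwise designate two local rungs leading to different strands. A post lies on at most two rungs. So, for a fixed strand, each class shares the end of its designated rung on that strand with at most one other class. Two classes that share such an end $p$ are consecutive among the classes with a designated rung to that strand, because the strand stays at $p$ between the two times. Thus **whenever we apply Lemma 9 below, we keep every other class under consideration and use only designated rungs**. This makes the neighbours distinct, at the cost of replacing the bound $m-1$ by $2(m-1)$.

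**Step 3: reducing to two strands.** Suppose $\Gamma$ has no partner, or has a partner $L'$ with $x_z\notin L\cup L'$. Then $Y_\Gamma$ has neighbours on two strands other than $L$, through its designated rungs or its chord. By Lemma 9, there are at most $\binom k2\cdot2(m-1)\le k^2m$ such classes. Discard them.

Losing a factor $k$, assume that the remaining classes have the same partner $L'$. At least $6m^2$ classes remain, and each has $x_z\in L\cup L'$.

Put $J(\Gamma)=[\min(z,\min\Gamma),\max\Gamma]$, and fix $t$. All but at most one of the classes with $t\in J(\Gamma)$ satisfy $z\le t<\min\Gamma$. For these, $Y_\Gamma$ has a neighbour on each of the following paths:

* the initial subpath of the strand containing $x_z$, ending at its last leap of index at most $t$;
* the path $L'[t+1,n]$, reached by the designated rung.

These paths are disjoint and avoid $Y_\Gamma$, and there are two possibilities for the first. By Lemma 9, at most $1+4(m-1)$ of the intervals $J(\Gamma)$ contain $t$. So there is a subfamily of at least $3m/2$ classes whose intervals $J(\Gamma)$ are disjoint. List it as $\Gamma_1,\Gamma_2,\dots$ in the order of these intervals.

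**Step 4: each class supplies a cross.** Let $\Gamma$ be one of these classes, and write $J=J(\Gamma)$. We find two disjoint paths, one from the start of $L[J]$ to the end of $L'[J]$, and one from the start of $L'[J]$ to the end of $L[J]$. They use only $L[J]\cup L'[J]$, local rungs, and the chords chosen for $\Gamma$. Call such a pair a *cross*.

Suppose $x_z\in L'$. Let $e=e_{y+1}$ if $z>y$, and $e=e_y$ if $z<y$. This rung is local. One of its ends lies strictly after the earlier of $x_y,x_z$ on that leap's strand. The other lies strictly before the later of them on the other strand. So one path can change strands along $E_\Gamma$ and the other along $e$.

Suppose $x_z\in L$, so that (4) holds. The rungs $e_{\alpha+1}$ and $e_{y+1}$ are local. Their ends on $L'$ are the predecessors of $x_{\alpha+1}$ and $x_{y+1}$, which are distinct and occur in this order. Take the following two paths.

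* Follow $L$ to $x_z$, then $E_\Gamma$ to $x_y$. Step to the successor of $x_y$, cross $e_{y+1}$, and continue along $L'$.
* Follow $L'$ to $e_{\alpha+1}$ and cross it. Step back to $x_\alpha$, follow $E'_\Gamma$ to $x_\beta$, and continue along $L$.

They form a cross.

**Step 5: the minor.** Consider the leaves of $R$ belonging to $\Gamma_2,\Gamma_4,\dots$, in this order. There are at least $m/2\ge(8d)^{h+1}$ of them. Apply the induction in the proof of Lemma 8 with $g=h+1$, taking this order as both orders. It gives a subdivided $\mathbb T_{h+1}$, say $R'$, whose leaves from left to right belong to even-indexed classes in increasing order.

Starting with $L$ and $L'$, substitute the crosses of any chosen set of odd-indexed classes. By (∗) and the disjointness of the intervals $J(\Gamma_i)$, this gives two disjoint paths $A,B$ avoiding $R^\circ$. For even $i$, their union meets $N_{\Gamma_i}$ exactly in its landing leap.

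A cross is available immediately before each even-indexed class. We may therefore choose the crosses so that the landing leaps of the leaves of $R'$ lie alternately on $A$ and $B$. They occur in order along both paths. Then $R'$, the corresponding paths $N_\Gamma$, and $A\cup B$ contain a subdivision of $D_h$, a contradiction. ∎

### Merging the marked classes

**Proof of Proposition 10.** The use of levels below is adapted from [4, 4.2].

Let $F_0$ be the union of the $U_\Gamma$ with $\Gamma$ marked, and give its vertices *level* zero. Start with $F=F_0$. While two components of $F$ are at distance less than $c$, add to $F$ a shortest path $M$ joining distinct components. Its interior avoids the previous $F$. Give its internal vertices level one more than the smaller of the levels of its ends. By induction, a vertex of level $g$ is joined to $F_0$, within $F$, by a path of length at most $gc$.

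When a vertex $v$ of level at least $g\ge1$ is added, it is the root of a subdivided $\mathbb T_g$ in $F$ that meets $F_0$ exactly in its leaves, with the leaves in distinct graphs $U_\Gamma$. To see this, let $v$ be internal to $M$. The ends of $M$ have level at least $g-1$ and lie in distinct components of the previous $F$. Attach to them minimal paths to $F_0$ if $g=1$, and the trees given by induction if $g>1$.

Consider a step before which all levels are less than $d$. Each vertex added at this step is within distance $dc$ of two distinct marked $U_\Gamma$. It is therefore within distance $dc+\lambda/2<\lambda$ of two distinct $X_i$. By (F4), it is at distance at least $c$ from every ordinary part. By (3), it is at distance at least $\lambda/2-dc=c$ from every $X_i$ in an unmarked class.

So the first vertex of level $d$ would give a tree forbidden by Lemma 11. Hence level $d$ is never reached, and these distance bounds hold for all added vertices.

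Take as clusters the components of the final $F$, together with each individual $X_i$ in an unmarked class. Hypothesis 1 of Lemma 7 holds. Two clusters at distance less than $c$ must be $X_\alpha$ and $X_\beta$, with $\alpha<\beta$ in the same unmarked class $\Gamma$. Suppose both are clusters of intervals, so that $\{\alpha\}$ and $\{\beta\}$ are intervals. We show that $x_\alpha$ and $x_\beta$ lie on the same path of $H'$.

Consider an interval of size at least two lying between $\alpha$ and $\beta$. Its cluster is a component of $F$, and contains no $X_i$ with $i$ beyond the end of the interval. So both ends of the interval belong to marked classes with maxima less than $\beta\le\max\Gamma$. Since $\Gamma$ is unmarked, neither of these two leaps lies on $\sigma(\Gamma)$.

Now follow $\sigma(\Gamma)$ from $x_\alpha$ to $x_\beta$. Its first and last edges survive in $H'$. For each intermediate leap $x_i$, there are two possibilities.

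* $\{i\}$ is an interval. Then both legs at $x_i$ survive.
* $i$ lies in the interior of an interval. Then the rungs $e_i$ and $e_{i+1}$ survive. Since $\Gamma$ is straight, $w_i=w_{i+1}$, so these rungs form a path between the two neighbours of $x_i$.

Thus $x_\alpha$ and $x_\beta$ are connected in $H'$, and Lemma 7 applies. ∎

**Proof of Theorem 1.** Put $K=10^5d$. Inequality (1) remains true when $k$ is decreased. So we keep $d$ fixed and use induction on $k$, for all $c$ simultaneously. The case $k=0$ is trivial.

Let $k\ge1$, and suppose that no family of at most $k$ balls of radius $K^kc$ separates $S$ from $T$. The induction hypothesis, applied with distance $Kc$, gives $k$ paths pairwise at distance at least $Kc$. For $r=(2d+3)c$ we have $10^4r\le Kc$. So Theorem 6 gives an $r$-frame of order $k$, and Proposition 10 gives the required $k+1$ paths. ∎

## 7. Sharpness and consequences

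In this section $A$ and $B$ denote the two added paths of $D_h$.

**Proof of Theorem 2.** A minor-closed class omitting some $D_h$ has the property by Theorem 1. For the converse, we show that the counterexamples of [9] are minors of the graphs $D_h$.

Take $\mathbb T_b$ with leaves $u_1,\dots,u_n$, a disjoint path $v_1\cdots v_{2n+2}$, and all edges $u_iv_{2i-1}$ and $u_iv_{2i+2}$. Let $S$ consist of the root, $v_1$ and $v_2$. Let $T$ consist of the root, $v_{2n+1}$ and $v_{2n+2}$. Given $\ell$, take $b$ sufficiently large and replace each edge outside the tree by a sufficiently long path. Nguyen, Scott and Seymour [9] proved that the resulting graph has no three $S$–$T$ paths pairwise at distance at least three, and that no two balls of radius $\ell$ separate $S$ from $T$.

Before subdivision, the edges outside the tree form two disjoint paths together with the edges $f_i=v_{2i-1}v_{2i}$, $1\le i\le n+1$. These edges join the two paths in order, and $u_i$ lies on one of the paths between $f_i$ and $f_{i+1}$.

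In $D_{b+g+2}$, use the top copy of $\mathbb T_b$ as the tree, and $A,B$ as the two paths. Below the $i$th leaf of this tree lie four copies of $\mathbb T_g$. Use them as follows.

* Represent $f_i$ by a path from $A$ to $B$ through the first leaf, the root and the last leaf of the first copy.
* When $i=n$, represent $f_{n+1}$ in the same way in the fourth copy.
* Represent $u_i$ by contracting a path from the $i$th leaf of $\mathbb T_b$, through the last leaf of the second copy, to the appropriate one of $A,B$.

Every edge outside the tree is now represented by a path whose length tends to infinity with $g$. So every counterexample above is a minor of some $D_h$. ∎

**Proof of Corollary 3.** Call a word *non-crossing* if it has no subsequence $xyxy$ with $x\ne y$. For such a word and large $h$, we can assign its positions in order to leaves of $\mathbb T_h$, and find disjoint subtrees, one for each letter, containing the leaves assigned to that letter.

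This follows by induction on the number of letters, the case of one letter being trivial. A letter whose first and last occurrences are closest together occupies consecutive positions. Delete it and represent the remaining word. Then deepen the tree, extending each assigned leaf downwards by a path. At an assigned leaf next to the deleted positions, send this path into the child away from those positions. The subtree of the other child serves the deleted letter.

For $K_{4,t}$, use the word $1\,2\cdots t\mid t\cdots2\,1$, and cut both $A$ and $B$ at the bar. Each of the $t$ subtrees is adjacent to all four resulting subpaths. So $K_{4,t}$ is a minor of some $D_h$. Every fixed surface excludes $K_{4,t}$ for large $t$, by Euler's formula. This proves assertion 1.

For $K_7$, use the non-crossing word
$$1\,2\,3\,4\;x\,\rho\;5\,6\ \mid\ 6\,5\;y\,\rho\;7\,8\ \mid\ 8\,7\;z\,\rho\;4\,3\,2\,1 .$$
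Cut $A$ and $B$ at the bars into $A_1,A_2,A_3$ and $B_1,B_2,B_3$. Take these six paths and the subtree of $\rho$ as branch sets. That subtree is adjacent to all six paths. Also $A_i$ is adjacent to $A_{i+1}$, and $B_i$ to $B_{i+1}$. The other subtrees supply the remaining connections:

* $x,y,z$ join $A_i$ to $B_i$ for $i=1,2,3$;
* $5,6$ join $A_1$ to $B_2$ and $B_1$ to $A_2$;
* $7,8$ join $A_2$ to $B_3$ and $B_2$ to $A_3$;
* $1,2,3,4$ join each of $A_1,B_1$ to each of $A_3,B_3$.

So $K_7$ is a minor of some $D_h$. Graphs of tree-width at most five have no $K_7$ minor, so the positive parts of assertions 2 and 3 follow.

For the negative parts it suffices to show that $D_h$ has tree-width at most six, since it then has no $K_8$ minor. Extend $A$ and $B$ by one vertex each. If $v\in\mathbb T_h$ has descendant leaves $u_i,\dots,u_j$, put
$$\partial v=\{v,a_i,b_i,a_{j+1},b_{j+1}\}.$$
Subdivide each edge of $\mathbb T_h$ once, and assign bags as follows.

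* A leaf $v$ gets $\partial v$.
* The vertex subdividing the edge from $v$ to a child $v'$ gets $\{v\}\cup\partial v'$.
* A vertex $v$ with children $v',v''$ gets $(\{v\}\cup\partial v'\cup\partial v'')\setminus\{v',v''\}$.

This is a tree-decomposition with bags of size at most seven. ∎
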